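\documentclass[reqno,11pt,centertags]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{titlepage}
\begin{center}
{\bf Continuity of the Integrated Density of States\\
for Random Potentials of Indefinite Sign}

\vspace{0.6cm}
{\bf Abstract}
\end{center}

\noindent
We prove a Wegner estimate for alloy-type Schr\"odinger operators on $\R^d$ whose single-site potential changes sign. It holds at all energies, for all disorder strengths and in all dimensions, and it covers every nonzero, continuous, compactly supported single-site potential. The estimate is linear in the volume. It gives the integrated density of states (IDS) the modulus of continuity $\exp(-|\log\epsilon|^\alpha)$ for every $\alpha<1/(2d)$. We also prove that, at every energy, the IDS is a locally Lipschitz function of the disorder parameter $\lambda>0$. It is uniformly H\"older continuous in $\lambda$, down to $\lambda=0$, wherever the unperturbed IDS is H\"older continuous in the energy.

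\vspace{0.5cm}
\end{titlepage}

\section{Introduction and Results.}

This paper concerns the integrated density of states (IDS) of the random Schr\"odinger operator
\begin{equation}\label{model}
H_\lambda=H_0+\lambda\sum_{j\in\Z^d}\omega_j u_j,\qquad u_j(x)=u(x-j),
\end{equation}
on $L^2(\R^d)$, when the single-site potential $u$ takes both signs. For $u\ge0$, Hislop, Klopp and Schenker \cite{HKS} showed that the IDS is H\"older continuous in the disorder $\lambda$, uniformly as $\lambda\to0$. They deduced this from a Wegner estimate \cite{W,CHK1}, which depends on the monotonicity of the eigenvalues in each $\omega_j$. We prove a Wegner estimate at all energies without monotonicity. We also extend the theorem of \cite{HKS} to potentials of indefinite sign, with a larger exponent.

The background operator is $H_0=(-i\nabla-A_0)^2+V_0$. We work under the following hypotheses.

\head{Hypothesis (H0).} {\it The potential $V_0$ is real, bounded and $\Z^d$-periodic. The vector potential $A_0$ is $C^1$ with bounded first derivatives, and $A_0(\cdot+m)-A_0$ is a gradient for each $m\in\Z^d$.}

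\head{Hypothesis (H1).} {\it The $\omega_j$ are independent and have a common density $h\in L^\infty(\R)$ supported in $[-1,1]$.}

\head{Hypothesis (H2).} {\it The function $u$ is real, bounded and compactly supported. For some $\kappa>0$ there is a ball on which $u\ge\kappa$, or a ball on which $u\le-\kappa$.}

\medskip
Every real $u\in C_c(\R^d)\setminus\{0\}$ satisfies (H2). The mean of $u$ may vanish, and its support may be arbitrarily small. Hypothesis (H0) allows Landau Hamiltonians. We take $0\le\lambda\le1$, which is no restriction on the disorder because $u$ can be rescaled.

Let $P_\lambda(\cdot)$ be the spectral projectors of $H_\lambda$, and let $\chi_0$ be the characteristic function of the unit cube. The IDS is
\[
N_\lambda(E)=\E\{\Tr\chi_0P_\lambda((-\infty,E])\chi_0\}.
\]
When $A_0$ is periodic, we also consider the operator $H^L_\lambda$ given by \eqref{model} on the torus $\T_L=\R^d/L\Z^d$, with $j\in\Z^d/L\Z^d$. Its spectral projectors are $P^L_\lambda(\cdot)$. Our main result is the following.

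\head{Theorem 1.1.} {\it Assume (H0)--(H2). Let $E_1<\infty$ and $0<\alpha<1/(2d)$. There is a constant $C$ such that, for all $0<\lambda\le1$ and all $E,E'\in[-E_1,E_1]$ with $0<|E-E'|\le1$,
\begin{equation}\label{main1}
|N_\lambda(E)-N_\lambda(E')|\le\frac C\lambda\exp\big(-\big|\log|E-E'|\big|^\alpha\big).
\end{equation}
If $A_0$ is periodic, then for all integers $L\ge L_0(d,u)$ and all intervals $I\subset[-E_1,E_1]$ with $0<|I|\le1$,
\begin{equation}\label{main2}
\E\{\Tr P^L_\lambda(I)\}\le\frac C\lambda\,L^d\exp\big(-\big|\log|I|\big|^\alpha\big).
\end{equation}}

This falls short of H\"older continuity in the energy, which we have not been able to prove. The modulus is, however, smaller than every negative power of $|\log|I||$, and this is enough for multiscale analysis (see section 5). In the disorder we obtain Lipschitz continuity.

\head{Theorem 1.2.} {\it Assume (H0)--(H2).

\smallskip\noindent
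{\rm (i)} For each $E_1<\infty$ there is a constant $C$ such that, for $|E|\le E_1$ and $0<\lambda'\le\lambda\le1$,
\begin{equation}\label{lip}
|N_\lambda(E)-N_{\lambda'}(E)|\le C\,\frac{\log^{d+1}(2/\lambda')}{\lambda'}\,(\lambda-\lambda').
\end{equation}

\noindent
{\rm (ii)} Suppose that $N_0$ is H\"older continuous with exponent $0<q_1\le1$ on a neighborhood of a compact interval $I$. For each $0<q_2<q_1/(1+q_1)$ there is a constant $C$ such that
\begin{equation}\label{hold}
|N_\lambda(E)-N_{\lambda'}(E)|\le C|\lambda-\lambda'|^{q_2},\qquad E\in I,\quad\lambda,\lambda'\in[0,1].
\end{equation}}

In \cite{HKS}, the bound \eqref{hold} is proved on $\R^d$ for $u\ge0$ and $q_2<q_1/(2q_1+3)$.

For $u\ge0$ much is now known. Combes, Hislop and Klopp \cite{CHK2} proved local Lipschitz continuity in the energy, and Hislop and Marx \cite{HM} studied the dependence on the single-site distribution. On the lattice, energy estimates that are uniform in $\lambda$ were obtained by Schenker \cite{S} and recently improved by Fischer and Hasler \cite{FH1,FH2}.

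For $u$ of indefinite sign and $d\ge2$, the known Wegner estimates on $\R^d$ restrict either the energy or the shape of $u$. Klopp \cite{Kl} treated energies below the spectrum of $H_0$. Hislop and Klopp \cite{HK} proved H\"older continuity of the IDS there, and in the gaps of $H_0$ at small disorder. The estimates of \cite{V,KV,LPTV} hold at all energies, but they require $u$ to be a linear combination of lattice translates of one nonnegative function, so that a change of the random variables restores monotonicity. Subharmonicity methods are available for lattice models \cite{Bo,ESS}, and transfer matrices for $d=1$ \cite{DSS}.

For a general $u$ and energies in the spectrum of $H_0$, the best estimate we have found in the literature is the deterministic bound of Bourgain and Klein \cite{BK}. For $A_0=0$ and $d=2,3$, it gives a modulus of continuity equal to a small negative power of the logarithm. It does not apply when $d\ge4$.

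We record two consequences. The first removes the factor $1/\lambda$ from \eqref{main1}.

\head{Corollary 1.3.} {\it Under the hypotheses of Theorem 1.2(ii), for each $0<\alpha<1/(2d)$ there is a constant $C$, independent of $\lambda\in[0,1]$, such that
\[
|N_\lambda(E)-N_\lambda(E')|\le C\exp\big(-\big|\log|E-E'|\big|^\alpha\big)
\]
for all $E,E'\in I$ with $0<|E-E'|\le1$.}

\medskip
The second gives the optimal Wegner estimate in two regimes. Case (a) is the regime of \cite{Kl}, where \cite{HK} gave H\"older exponents less than one. Case (b) reaches into the spectrum of $H_0$.

\head{Corollary 1.4.} {\it Assume (H0)--(H2), with $A_0$ periodic. Let $I$ be a compact interval and let $\lambda>0$. Suppose that either

{\rm (a)} $I\subset(-\infty,\inf\sigma(H_0))$, or

{\rm (b)} $H_0=-\Delta$, $\int u\ne0$, $I\subset(-\infty,\pi^2)$, and $\lambda$ is sufficiently small.

\noindent
Then $\E\{\Tr P^L_\lambda(J)\}\le C_\lambda L^d|J|$ for all intervals $J\subset I$ and all $L\ge L_0$. In particular, $N_\lambda$ is Lipschitz continuous on $I$.}

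\medskip
The proofs are based on a random integer $m_j$. It counts the approximate eigenfunctions at a fixed energy that are visible near the site $j$, as $\omega_j$ runs through a set of well-separated values. In section 2 we show that if $m_j$ is large, then many linear combinations of these functions almost vanish on $\supp u_j$. These combinations are approximate eigenfunctions for \emph{every} value of $\omega_j$, and by unique continuation they are visible at other sites $i$. Then either $\omega_i$ lies in a small set, or $m_i$ is much larger than $m_j$. This growth cannot go on forever. In section 3 we turn this into a tail bound for $m_j$ and prove Theorem 1.1. Theorem 1.2 and the corollaries are proved in section 4, and section 5 contains some comments.

Several ingredients are borrowed. The orthogonality and sign argument in Proposition 2.2 is an approximate version of a familiar one for Hermitian pencils \cite{GLR}. The dimension count by Poincar\'e and Caccioppoli inequalities follows Colding and Minicozzi \cite{CM} and Bebendorf and Hackbusch \cite{BH}. Combining such a count with unique continuation is the strategy of \cite{BK}. Lemma 2.3 is a weighted form of the scale-free unique continuation principle of \cite{RV}.

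\section{Counting Approximate Eigenfunctions.}

In this section and the next, the space $X$ is $\R^d$ or $\T_L$. Sites $i,j$ belong to $\Z^d$ or $\Z^d/L\Z^d$, and $|i-j|$ is their distance. We consider
\[
H=H_0+\sum_jt_ju_j,\qquad t_j\in[-1,1],
\]
and a fixed energy $|E|\le E_1$. The estimates use only the bounds on $V_0$ and on the derivatives of $A_0$, and not their periodicity. Constants $C,c>0$ may depend on these bounds, on $d,u,h,E_1$, and on exponents that have been fixed. They never depend on $X,j,t,E,\lambda$, or on the parameters $\eta,\Gamma$ introduced below.

We may translate the origin and replace $(u,\omega)$ by $(-u,-\omega)$. So we assume that $u\ge\kappa$ on the ball $B(0,2r_0)$. Fix an integer $R$ with $\supp u\subset(-R,R)^d$. Put $R_1=\sqrt d\,(R+3)$ and $Q_j(s)=j+(-s,s)^d$, and define
\[
O_j=B(j,r_0),\qquad Q_j=Q_j(R),\qquad Q_j'=Q_j(R+3),\qquad B_j=B(j,R_1+3).
\]
We choose $L_0$ so that $B_j$ embeds in $\T_L$ for $L\ge L_0$. The norm of $L^2(S)$ is written $\|\cdot\|_S$.

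Let $D=-i\nabla-A_0$. Two elementary facts will be used repeatedly. First, conjugation by $e^{iA_0(j)\cdot x}$ turns $H-E$, on $B_j$, into $-\Delta$ plus lower order terms with uniformly bounded coefficients. We call this the \emph{local gauge}. Second, for real $\zeta\in C_c^\infty(X)$ and $\psi$ in the domain $\mathcal D$ of $H_0$, we have
$\|D(\zeta\psi)\|^2=\Re\langle\zeta^2\psi,D^2\psi\rangle+\|\psi\nabla\zeta\|^2$.
This gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\|\zeta D\psi\|^2\le2\Re\langle\zeta^2\psi,(H-E)\psi\rangle+C\|\zeta\psi\|^2+C\|\psi\nabla\zeta\|^2 .
\end{equation}

Let $0<\eta\le1$, and let $\Gamma:X\to[\eta,1]$ be measurable. We measure how far $\psi\in\mathcal D$ is from being an eigenfunction by the form
\begin{equation}\label{form}
q_\Gamma(\psi)=\|\Gamma^{-1/2}(H-E)\psi\|^2+\|\Gamma^{1/2}\psi\|^2 .
\end{equation}
One may think of $\Gamma$ as an energy resolution that varies in space. For a bounded set $S$ and $K>0$, let $n(S,K,\Gamma)$ be the largest dimension of a subspace of $\mathcal D$ whose nonzero elements satisfy
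\[
\|\psi\|_S^2>K\,q_\Gamma(\psi).
\]
On the Hilbert space $(\mathcal D,q_\Gamma)$, the form $\|\psi\|^2_S$ is compact and has norm at most $1/\eta$. The integer $n(S,K,\Gamma)$ is the number of its eigenvalues above $K$. Hence $\|\psi\|_S^2\le Kq_\Gamma(\psi)$ on a subspace of codimension $n(S,K,\Gamma)$, and
\begin{equation}\label{zero}
n(S,K,\Gamma)=0\qquad\text{for }K\ge1/\eta .
\end{equation}
Since it is defined by a strict inequality, $n(S,K,\Gamma)$ is lower semicontinuous in $(t,E)$, and therefore measurable.

We say that $s_1,\dots,s_k\in[-1,1]$ are \emph{$\delta$-separated} if $|s_a-s_b|\ge\delta$ for $a\ne b$, where $0<\delta\le1$. The first lemma says that solutions belonging to separated values of one coupling constant are quantitatively independent.

\head{Lemma 2.1.} {\it Let $A$ be the operator $H-E$ with $t_j=0$. Let $s_1,\dots,s_k$ be $\delta$-separated, let $\psi_a\in\mathcal D$, and put $f_a=(A+s_au_j)\psi_a$. Then
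\begin{equation}\label{indep}
\max_a\|\psi_a\|_{O_j}\le\Theta\,\Big(\Big\|\sum_a\psi_a\Big\|_{Q_j}+\sum_a\|f_a\|\Big),\qquad\Theta=(2/\delta)^k(Ck^3)^{k^2}.
\end{equation}}

\head{Proof.} We omit the index $j$. For $p\ge0$, put $\varphi_p=\sum_as_a^p\psi_a$ and $F_p=\sum_as_a^pf_a$. Let $\epsilon=\sum_a\|f_a\|$. Then
\begin{equation}\label{chain}
A\varphi_p=F_p-u\varphi_{p+1},\qquad\|F_p\|\le\epsilon .
\end{equation}
Choose $\chi\in C_c^\infty(B(j,2r_0))$ with $0\le\chi\le1$ and $\chi=1$ on $O$. Let $x_p=\|\chi^{2p}\varphi_p\|+\epsilon$, where $\chi^0$ means the characteristic function of $Q$.

Let $p\ge1$. By \eqref{chain}, and \eqref{cacc} with $\zeta=\chi^{2p+1}$,
\begin{equation}\label{grad}
\|\chi^{2p+1}D\varphi_p\|\le Cp\,(x_p+x_{p+1}).
\end{equation}
Since $u\ge\kappa$ on $\supp\chi$,
\[
\kappa\|\chi^{2p}\varphi_p\|^2\le\langle\chi^{4p}\varphi_p,u\varphi_p\rangle
=\langle\chi^{4p}\varphi_p,F_{p-1}\rangle-\langle A(\chi^{4p}\varphi_p),\varphi_{p-1}\rangle .
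\]
The product rule and \eqref{chain} give the pointwise bound
\[
|A(\chi^{4p}\varphi_p)|\le Cp^2\chi^{2p-2}\big(|F_p|+\chi^{2p+2}|\varphi_{p+1}|+\chi^{2p+1}|D\varphi_p|+\chi^{2p}|\varphi_p|\big).
\]
Together with \eqref{grad}, these imply
\[
x_p^2\le Cp^3\,x_{p-1}(x_p+x_{p+1}).
\]
Put $y_p=\max_{p'\le p}x_{p'}$. With $M=Ck^3\ge1$, it follows that
\begin{equation}\label{convex}
y_p^2\le My_{p-1}y_{p+1},\qquad1\le p\le k-1 .
\end{equation}

The monic polynomial $\prod_a(s-s_a)$ vanishes at each $s_a$, and the absolute values of its coefficients sum to at most $2^k$. It expresses $\varphi_k$ through $\varphi_0,\dots,\varphi_{k-1}$ and gives $y_k\le2^ky_{k-1}$. If $y_0>0$, downward induction in \eqref{convex} yields $y_p/y_{p-1}\le(2M)^k$ for $1\le p\le k$. Hence
\[
y_{k-1}\le(2M)^{k^2}x_0 .
\]
If $y_0=0$, this follows directly from \eqref{convex}.

Finally, let $\sum_{p<k}c_{ap}s^p=\prod_{b\ne a}(s-s_b)/(s_a-s_b)$. Then $\psi_a=\sum_{p<k}c_{ap}\varphi_p$ and $\sum_p|c_{ap}|\le(2/\delta)^k$. This proves \eqref{indep}. $\Box$

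\medskip
Let $K(k,\delta)=(6k\Theta/\delta)^2$, so that
\begin{equation}\label{logK}
\log K(k,\delta)\le Ck^2\log(2k)+Ck\log(2/\delta).
\end{equation}
The central quantity of the paper is
\begin{equation}\label{defm}
m_j(\Gamma)=\sup\ \sum_{a=1}^k n\big(O_j,K(k,\delta),\Gamma\big)\Big|_{t_j=s_a}.
\end{equation}
The supremum is over all $k\ge1$, all $0<\delta\le1$, and all $\delta$-separated $s_1,\dots,s_k$. It is lower semicontinuous in $(t,E)$, and \emph{it does not depend on $t_j$}. Although $m_j$ adds the contributions of many values of $t_j$, it is controlled by the operator at any single value.

\head{Proposition 2.2.} {\it There are constants $C_1,c_1>0$ with the following property. Let $\ell\ge1$ be an integer, and let $\Gamma'=\max(\Gamma,e^{-\ell}1_{Q_j'})$. Then, for every $t$,
\begin{equation}\label{key}
m_j(\Gamma)\le C_1\ell^d+2\,n(Q_j',c_1e^\ell,\Gamma').
\end{equation}}

\head{Proof.} We omit the index $j$ and keep the notation of Lemma 2.1. Fix $\delta$-separated $s_1,\dots,s_k$ and put $K=K(k,\delta)$. Let $q^a$ be the form $q_\Gamma$ at $t_j=s_a$. Choose a subspace $W_a$ of largest dimension whose nonzero elements satisfy $\|\psi\|_O^2>Kq^a(\psi)$. We have to bound $m=\sum_a\dim W_a$.

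\smallskip
{\it Step 1: a subspace on which $H-E$ is bounded above.}
Write $W_a=W_a^+\oplus W_a^-$, where $\pm\langle\psi,u\psi\rangle\ge0$ on $W_a^\pm$. For one of the two signs, $\sum_a\dim W_a^\pm\ge m/2$. Fix that sign and put $s_*=\mp1$. Then
\begin{equation}\label{sign}
(s_*-s_a)\langle\psi_a,u\psi_a\rangle\le0\qquad\text{for }\psi_a\in W_a^\pm .
\end{equation}

Take $\psi_a\in W_a^\pm$, and put $\psi=\sum_a\psi_a$, $F=\sum_af_a$ and $\varrho=\max_aq^a(\psi_a)^{1/2}$. As $\Gamma\le1$, we have $\|f_a\|\le\varrho$. Lemma 2.1 gives
\[
\varrho\le K^{-1/2}\max_a\|\psi_a\|_O\le\frac\delta{6k}\big(\|\psi\|_Q+k\varrho\big),
\]
and hence
\begin{equation}\label{rho}
\varrho\le\frac\delta{3k}\|\psi\|_Q .
\end{equation}
In particular, $\psi$ vanishes on $Q$ only if every $\psi_a$ is zero. So these sums $\psi$ form a space $W$ of dimension at least $m/2$. For any value of $t_j$, we have
\begin{equation}\label{outside}
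(H-E)\psi=F\ \text{ outside }Q,\qquad\|\Gamma^{-1/2}F\|+\|\Gamma^{1/2}\psi\|\le\|\psi\|_Q .
\end{equation}

By \eqref{form}, $|\langle\psi_b,f_a\rangle|\le\varrho^2$ for all $a,b$. Since $A$ is symmetric,
\[
(s_a-s_b)\langle\psi_b,u\psi_a\rangle=\langle\psi_b,f_a\rangle-\langle f_b,\psi_a\rangle .
\]
Thus $|\langle\psi_b,u\psi_a\rangle|\le2\varrho^2/\delta$ for $a\ne b$. Using \eqref{sign} for the diagonal terms, and then \eqref{rho}, we find
\[
\langle\psi,(A+s_*u)\psi\rangle=\sum_{a,b}\big\{\langle\psi_b,f_a\rangle+(s_*-s_a)\langle\psi_b,u\psi_a\rangle\big\}
\le\frac{5k^2\varrho^2}\delta\le\|\psi\|_Q^2 .
\]
Therefore, for any value of $t_j$,
\begin{equation}\label{upper}
\langle\psi,(H-E)\psi\rangle\le(1+2\|u\|_\infty)\|\psi\|_Q^2,\qquad\psi\in W .
\end{equation}
The bounds \eqref{outside} and \eqref{upper} no longer involve $k$ or $\delta$.

\smallskip
{\it Step 2: most of $W$ is small near $Q$.}
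Let $0\le\zeta\le1$ be a smooth cutoff equal to $1$ on $Q$. By \eqref{outside} and \eqref{upper},
\[
\Re\langle\zeta^2\psi,(H-E)\psi\rangle=\langle\psi,(H-E)\psi\rangle-\Re\langle(1-\zeta^2)\psi,F\rangle\le C\|\psi\|_Q^2 .
\]
So \eqref{cacc} gives
\begin{equation}\label{cacc2}
\|D\psi\|_{Q(s)}\le\frac C{s'-s}\|\psi\|_{Q(s')},\qquad R\le s<s'\le R+3,\quad\psi\in W .
\end{equation}

Divide $Q'$ into cubes of side $1/(M\ell)$, where $M$ is a large integer. Let $W'$ consist of those $\psi\in W$ which, in the local gauge, have mean zero on every small cube. For $0\le p\le\ell$, the cube $Q^p=Q(R+2+p/\ell)$ is a union of small cubes, up to a null set. For $\psi\in W'$ and $p<\ell$, Poincar\'e's inequality and \eqref{cacc2} yield
\[
\|\psi\|_{Q^p}\le\frac C{M\ell}\big(\|D\psi\|_{Q^p}+\|\psi\|_{Q^p}\big)\le\frac CM\|\psi\|_{Q^{p+1}} .
\]
Fix $M$ so that the last factor $C/M$ is at most $e^{-1}$. Then $\dim W'\ge m/2-C\ell^d$. Iterating $\ell$ times, and using \eqref{cacc2} once more, we get
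\begin{equation}\label{small}
\|\psi\|_{Q(R+2)}\le e^{-\ell}\|\psi\|_{Q'},\qquad\|D\psi\|_{Q(R+1)}\le Ce^{-\ell}\|\psi\|_{Q'},\qquad\psi\in W' .
\end{equation}

\smallskip
{\it Step 3: removing $Q$.}
Fix $\zeta\in C_c^\infty(Q(R+1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q$. For $\psi\in W'$, let $\tilde\psi=(1-\zeta)\psi$. By \eqref{small}, $\|\tilde\psi\|_{Q'}\ge\frac12\|\psi\|_{Q'}$, which is positive if $\psi\ne0$. So the map $\psi\mapsto\tilde\psi$ is injective.

We have $(H-E)\tilde\psi=(1-\zeta)F-[H,\zeta]\psi$. The commutator is supported in $Q(R+1)$, where $\Gamma'\ge e^{-\ell}$. From \eqref{outside} and \eqref{small},
\begin{align*}
\|\Gamma'^{-1/2}(H-E)\tilde\psi\|&\le\|\Gamma^{-1/2}F\|+e^{\ell/2}\|[H,\zeta]\psi\|\le Ce^{-\ell/2}\|\psi\|_{Q'},\\
\|\Gamma'^{1/2}\tilde\psi\|&\le\|\Gamma^{1/2}\psi\|+e^{-\ell/2}\|\psi\|_{Q'}\le2e^{-\ell/2}\|\psi\|_{Q'} .
\end{align*}
Thus $\|\tilde\psi\|_{Q'}^2>c_1e^\ell q_{\Gamma'}(\tilde\psi)$ for $\psi\in W'\setminus\{0\}$, with a suitable $c_1$. It follows that $n(Q',c_1e^\ell,\Gamma')\ge m/2-C\ell^d$, which proves \eqref{key}. $\Box$

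\medskip
Choose the least $\ell\ge1$ with $c_1e^\ell\ge1/\eta$. Then \eqref{key} and \eqref{zero} give the deterministic bound
\begin{equation}\label{apriori}
m_j(\Gamma)\le C\log^d(2/\eta).
\end{equation}
This is too weak for Theorem 1.1, and we shall use only its finiteness.

The next lemma passes from the cube $Q'_j$ back to the balls $O_i$. The very fast decay of the weights is needed in section 3.

\head{Lemma 2.3.} {\it There are constants $C,c_2>0$ such that, for all $j$ and all $\psi\in\mathcal D$,
\begin{equation}\label{ucp}
\|\psi\|_{Q'_j}^2\le C\sum_i\exp\big(-e^{c_2|i-j|}\big)\big(\|\psi\|_{O_i}^2+\|(H-E)\psi\|_{B_i}^2\big).
\end{equation}
Consequently, for all sufficiently large $\ell$ and all $\Gamma$,
\begin{equation}\label{spread}
n(Q_j',c_1e^\ell,\Gamma)\le\sum_in(O_i,e^{y_i},\Gamma),\qquad y_i=\tfrac12\big(\ell+e^{c_2|i-j|}\big).
\end{equation}}

\head{Proof.} We use the interior Carleman estimate for the Laplacian (see, for example, \cite[Section 3]{LL}). Let $\mathcal A=\{r_0/4<|x|<R_1+2\}$, and let $\Phi(x)=e^{-a|x|^2}$ with $a$ large and fixed. Then, for all large $\tau$ and all $v\in H^2$ with compact support in $\mathcal A$,
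\[
\tau^3\|e^{\tau\Phi}v\|^2+\tau\|e^{\tau\Phi}\nabla v\|^2\le C\|e^{\tau\Phi}\Delta v\|^2 .
\]
We center this estimate at the site $i$ and work in the local gauge. For large $\tau$, the lower order terms are absorbed by the left side, so $\Delta$ may be replaced by $H-E$.

Apply it to $v=\zeta\psi$, where $\zeta\in C_c^\infty(\mathcal A)$ equals $1$ for $r_0/2\le|x|\le R_1+1$. The commutator $[H,\zeta]\psi$ has a part in $\{|x|\le r_0/2\}$ and a part in $\{|x|\ge R_1+1\}$. We bound both by \eqref{cacc}. Since $\Phi\le1$ is strictly decreasing in $|x|$, we obtain
\[
\|\psi\|_{Q_i'}\le Ce^{-c\tau}\|\psi\|_{B_i}+Ce^{\tau}b_i,\qquad b_i=\|\psi\|_{O_i}+\|(H-E)\psi\|_{B_i}.
\]
Put $z_i=\|\psi\|_{Q_i'}$. It follows that there are constants $\beta,R_2>0$ with
\begin{equation}\label{three}
z_i\le\theta\max_{|i'-i|\le R_2}z_{i'}+C\theta^{-\beta}b_i\qquad\text{for all }0<\theta\le1 .
\end{equation}

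Define $c_2$ by $e^{c_2R_2}-1=1/(2\beta)$. Let $w_i=\exp(-e^{c_2|i-j|})$ and $S=\sup_iw_iz_i<\infty$. For $|i'-i|\le R_2$ we have $w_i/w_{i'}\le w_i^{-1/(2\beta)}$. Taking $\theta=\frac12w_i^{1/(2\beta)}$ in \eqref{three}, we get
\[
w_iz_i\le\tfrac12S+Cw_i^{1/2}b_i .
\]
Hence $z_j\le eS\le C\sup_iw_i^{1/2}b_i$, which implies \eqref{ucp}.

By \eqref{zero}, the sum in \eqref{spread} is finite. There is a subspace of $\mathcal D$, of codimension at most this sum, on which $\|\psi\|^2_{O_i}\le e^{y_i}q_\Gamma(\psi)$ for all $i$. We also have $\|(H-E)\psi\|^2\le q_\Gamma(\psi)$. On this subspace, \eqref{ucp} gives $\|\psi\|^2_{Q'_j}\le Ce^{\ell/2}q_\Gamma(\psi)$. This proves \eqref{spread} as soon as $Ce^{\ell/2}\le c_1e^\ell$. $\Box$

\section{Proof of Theorem 1.1.}

Now let $t_j=\lambda\omega_j$. These variables are independent, with densities bounded by $\|h\|_\infty/\lambda$. In this section, randomness enters only through the following observation. Let $\Gamma$ be nonrandom, let $K\ge K(k,\delta)$, and let $b>0$. Then
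\begin{equation}\label{onesite}
\PP\{n(O_i,K,\Gamma)>b\}\le\PP\{m_i(\Gamma)>kb\}+Ck\delta/\lambda .
\end{equation}
To see this, fix all the variables except $t_i$. This fixes $m_i(\Gamma)$. If $m_i(\Gamma)\le kb$, then by \eqref{defm} the set of $t_i\in[-1,1]$ with $n(O_i,K,\Gamma)>b$ does not contain $k$ points that are $\delta$-separated. It is therefore covered by fewer than $k$ intervals of length $2\delta$, and \eqref{onesite} follows.

\head{Proposition 3.1.} {\it Let $0<\gamma<1/d$. There is a constant $C$ such that, for all $j$, all $0<\eta\le1$ and all nonrandom $\Gamma:X\to[\eta,1]$,
\begin{equation}\label{tail}
\PP\{m_j(\Gamma)>s\}\le\frac C\lambda\,e^{-s^\gamma},\qquad s\ge0 .
\end{equation}}

\head{Proof.} Fix $\eta$, and let
\[
T(s)=\sup_{j,\Gamma}\PP\{m_j(\Gamma)>s\},
\]
where $\Gamma$ ranges over the nonrandom functions with values in $[\eta,1]$. By \eqref{apriori}, $T(s)$ vanishes beyond a point that depends on $\eta$. The threshold $s_0$ below is independent of $\eta$.

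Let $s\ge s_0$, and put $\ell=\lfloor(s/(2C_1))^{1/d}\rfloor$. Fix $j$ and $\Gamma$. The function $\Gamma'$ of Proposition 2.2 is again nonrandom, with values in $[\eta,1]$. By \eqref{key} and \eqref{spread},
\[
m_j(\Gamma)\le\frac s2+2\sum_in(O_i,e^{y_i},\Gamma').
\]
Let $p_i=c(1+|i-j|)^{-d-1}$, with $c$ so small that $\sum_ip_i\le1/4$. If $m_j(\Gamma)>s$, then $n(O_i,e^{y_i},\Gamma')>p_is$ for some $i$.

Choose $0<\varepsilon<1/3$ with $(1-3\varepsilon)/d>\gamma$, and set
\[
k_i=\lceil y_i^\varepsilon\rceil,\qquad\delta_i=\exp(-y_i^{1-2\varepsilon}).
\]
If $s_0$ is large, then every $y_i$ is large, and \eqref{logK} gives $K(k_i,\delta_i)\le e^{y_i}$. So \eqref{onesite} applies, and
\begin{equation}\label{rec0}
\PP\{m_j(\Gamma)>s\}\le\sum_iT(k_ip_is)+\frac C\lambda\sum_ik_i\delta_i .
\end{equation}

We have $y_i\ge\ell^{1/2}e^{c_2|i-j|/2}$, so $k_i$ grows exponentially in $|i-j|$. For large $s_0$, this gives $k_ip_i\ge2(1+|i-j|)$ for all $i$. Moreover,
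\[
k_i\delta_i\le C\exp(-2y_i^{1-3\varepsilon})\le C\exp\big(-(\ell/2)^{1-3\varepsilon}\big)\exp\big(-(e^{c_2|i-j|}/2)^{1-3\varepsilon}\big),
\]
so that $\sum_ik_i\delta_i\le Ce^{-s^\gamma}$. Taking the supremum over $j$ and $\Gamma$ in \eqref{rec0}, we arrive at
\begin{equation}\label{rec}
T(s)\le\sum_{i\in\Z^d}T\big(2(1+|i|)s\big)+\frac C\lambda e^{-s^\gamma},\qquad s\ge s_0 .
\end{equation}

Increase $s_0$ so that
\[
\sum_{i\in\Z^d}\exp\big(s^\gamma-(2(1+|i|)s)^\gamma\big)\le\tfrac12\qquad\text{for }s\ge s_0 .
\]
The number $T_*=\sup_{s\ge s_0}e^{s^\gamma}T(s)$ is finite, because $T$ eventually vanishes. By \eqref{rec}, $T_*\le T_*/2+C/\lambda$. This proves \eqref{tail} for $s\ge s_0$. Since $\lambda\le1$, the remaining values of $s$ are covered by enlarging $C$. $\Box$

\head{Proof of Theorem 1.1.} Let $P$ be the spectral projector of $H$ for $[E-\eta,E+\eta]$, and put
\[
\nu=\sup_j\E\{\Tr1_{Q_j'}P1_{Q_j'}\}.
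\]
The diamagnetic bound on the heat kernel gives $\nu\le C$. Both \eqref{main1} and \eqref{main2} will follow if we show that, for small $\eta$,
\begin{equation}\label{local}
\nu\le\frac C\lambda e^{-x^\alpha},\qquad x=\log(1/\eta).
\end{equation}

We first bound the norm of $1_{O_j}P1_{O_j}$. Take the constant function $\Gamma=\eta$. For $\psi$ in the range of $P$, we have $q_\eta(\psi)\le2\eta\|\psi\|^2$. So, on the event $n(O_j,\eta^{-1/2},\eta)=0$, we have $\|1_{O_j}P1_{O_j}\|\le2\eta^{1/2}$.

Choose $\gamma<1/d$ and $\varepsilon>0$ with $\gamma(1/2-\varepsilon)>\alpha$. Put $k=\lceil x^{1/2-\varepsilon}\rceil$ and $\delta=e^{-\sqrt x}$. By \eqref{logK}, $K(k,\delta)\le\eta^{-1/2}$ for small $\eta$. We apply \eqref{onesite} with $b=1/2$, and then \eqref{tail}, to obtain
\begin{equation}\label{norm}
\E\{\|1_{O_j}P1_{O_j}\|\}\le2\eta^{1/2}+\frac C\lambda\big(e^{-(k/2)^\gamma}+k\delta\big)\le\frac C\lambda e^{-x^\alpha}.
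\end{equation}

It remains to replace the norm by a trace. Let $\theta>0$. In the local gauge, expand in the Neumann eigenfunctions of $O_i$ and bound the gradient by \eqref{cacc}. This gives an integer $M=M(\theta)$ and unit vectors $e_{i,1},\dots,e_{i,M}\in L^2(O_i)$ such that
\[
\|\psi\|_{O_i}^2\le\sum_{a=1}^M|\langle e_{i,a},\psi\rangle|^2+\theta\big(\|\psi\|_{B_i}^2+\|(H-E)\psi\|_{B_i}^2\big),\qquad\psi\in\mathcal D .
\]
Insert this in \eqref{ucp}, sum over an orthonormal basis of the range of $P$, and take expectations. We have $\langle e_{i,a},Pe_{i,a}\rangle\le\|1_{O_i}P1_{O_i}\|$ and $(H-E)^2P\le\eta^2P$. Each $B_i$ is covered by a bounded number of the cubes $Q'_{i'}$. By \eqref{norm}, the result is
\[
\nu\le\frac{CM}\lambda e^{-x^\alpha}+C(\theta+\eta^2)\nu .
\]
For small fixed $\theta$ and small $\eta$, the last term is at most $\nu/2$. This proves \eqref{local}. $\Box$

\section{Proof of Theorem 1.2.}

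Proposition 3.1 is uniform in $\eta$. It therefore bounds the number of times that the eigenvalues pass through a fixed energy when one coupling constant varies. Write
\[
\Lambda(\lambda)=\lambda^{-1}\log^{d+1}(2/\lambda).
\]

\head{Lemma 4.1.} {\it In the setting of section 3, suppose that for every $t$ the spectrum of $H$ below $E_1+1$ is discrete. Let $P_E$ be the projector onto $\ker(H-E)$, and let $\|\cdot\|_1$ be the trace norm. Then, for every $j$ and every Borel function $g\ge0$ supported in $[-E_1,E_1]$,
\begin{equation}\label{rice}
\E\Big\{\sum_Eg(E)\,\|P_Eu_jP_E\|_1\Big\}\le C\Lambda(\lambda)\int g(E)\,dE .
\end{equation}}

\head{Proof.} Fix all the variables except $t_j$, and write $H(s)$ for the operator with $t_j=s$. Let
\[
Z(E)=\sum_{s\in[-1,1]}\dim\ker(H(s)-E).
\]
Let $\overline m(E)$ be the lower limit of $m_j(\eta)$, at the energy $E$, along a fixed sequence $\eta\to0$. We claim that $Z(E)\le\overline m(E)$.

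Take distinct points $s_1,\dots,s_k$. They are $\delta$-separated for some $\delta$. Each space $\ker(H(s_a)-E)$ is finite dimensional, and by unique continuation none of its nonzero elements vanishes on $O_j$. On this space $q_\eta(\psi)=\eta\|\psi\|^2$. So, for small $\eta$, the whole space is counted by $n(O_j,K(k,\delta),\eta)$ at $t_j=s_a$. This proves the claim.

By Fatou's lemma and \eqref{tail} with $\gamma=1/(d+1)$,
\begin{equation}\label{mean}
\E\{\overline m(E)\}\le\int_0^\infty\min\big(1,C\lambda^{-1}e^{-s^\gamma}\big)\,ds\le C\log^{d+1}(2/\lambda).
\end{equation}

The discrete eigenvalues of $H(s)$, repeated according to multiplicity, form countably many analytic branches $E_p(s)$. The derivatives of the branches through $E$ are the eigenvalues of $P_Eu_jP_E$ on the range of $P_E$ \cite[Chapters II and VII]{Ka}. A change of variables on each nonconstant branch gives
\[
\int_{-1}^1\sum_pg(E_p(s))\,|E_p'(s)|\,ds\le\int g(E)\,\overline m(E)\,dE .
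\]
The density of $t_j$ is at most $\|h\|_\infty/\lambda$. Averaging over the other variables and using \eqref{mean}, we get \eqref{rice}. $\Box$

\head{Proof of Theorem 1.2.} (i) We may enlarge $E_1$, so it suffices to treat $|E|<E_1$. We first show that, on $\R^d$,
\begin{equation}\label{infvol}
\E\{|\Tr u\,g(H_\lambda)|\}\le C\Lambda(\lambda)\|g\|_{L^1},\qquad g\in C_c((-E_1,E_1)).
\end{equation}

Choose a constant $b>0$ such that $H+b\ge E_1+2$ for every $t$. Let $H^{(r)}=H_\lambda+b1_{\{|x|>r\}}$. This is a relatively compact perturbation of $H_\lambda+b$, so its spectrum below $E_1+1$ is discrete. Its background potential is bounded uniformly in $r$, and periodicity was not used in the estimates of sections 2 and 3. By Lemma 4.1, the bound \eqref{infvol} holds for $H^{(r)}$, uniformly in $r$.

By the Feynman--Kac--It\^o formula \cite{BHL}, the heat kernels of $H^{(r)}$ converge pointwise to those of $H_\lambda$ as $r\to\infty$, under a common Gaussian bound. Let $u_\pm$ be the positive and negative parts of $u$. Then $\Tr u_\pm e^{-\tau H^{(r)}}\to\Tr u_\pm e^{-\tau H_\lambda}$ for all $\tau>0$. The continuity theorem for Laplace transforms gives $\Tr u\,g(H^{(r)})\to\Tr u\,g(H_\lambda)$. Now \eqref{infvol} follows from Fatou's lemma.

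Define a signed measure $\Xi_\lambda$ by $\int g\,d\Xi_\lambda=\E\{\omega_0\Tr u\,g(H_\lambda)\}$. We differentiate $\E\{\Tr\chi_0e^{-\tau H_\lambda}\chi_0\}$ by Duhamel's formula. As in \cite{HKS}, we use the cyclicity of the trace per unit volume on covariant operators. This gives
\[
\frac d{d\lambda}\int e^{-\tau E}\,dN_\lambda(E)
=-\tau\sum_j\E\{\omega_j\Tr\chi_0u_je^{-\tau H_\lambda}\chi_0\}
=-\tau\int e^{-\tau E}\,d\Xi_\lambda(E),
\]
where the last step uses covariance under lattice translations. Integrate by parts in $E$ on the left, and then integrate in $\lambda$. By uniqueness of the Laplace transform, we have the identity of measures
\[
\big(N_\lambda(E)-N_{\lambda'}(E)\big)\,dE=-\int_{\lambda'}^\lambda d\Xi_s(E)\,ds .
\]
By \eqref{infvol}, $\Xi_s$ has a density bounded by $C\Lambda(s)$ on $(-E_1,E_1)$. As $\Lambda$ is decreasing, \eqref{lip} holds for almost every $E$. By Theorem 1.1, $N_\lambda$ and $N_{\lambda'}$ are continuous, so it holds for every $E$.

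\smallskip
(ii) Let $v=\|\sum_j|u_j|\|_\infty$. The min-max principle gives
\begin{equation}\label{sandwich}
N_0(E-v\lambda)\le N_\lambda(E)\le N_0(E+v\lambda).
\end{equation}
Hence
\begin{equation}\label{weak}
|N_\lambda(E)-N_0(E)|\le C\lambda^{q_1},\qquad E\in I,\quad0\le\lambda\le1 .
\end{equation}
Let $\lambda'<\lambda$, and put $a=(\lambda-\lambda')^{1/(1+q_1)}$. If $\lambda'\le a$, then $\lambda\le2a$, and \eqref{weak} bounds the left side of \eqref{hold} by $Ca^{q_1}$. If $\lambda'>a$, then \eqref{lip} bounds it by $Ca^{q_1}\log^{d+1}(2/a)$. In both cases \eqref{hold} follows. $\Box$

\head{Proof of Corollary 1.3.} Choose $\alpha<\alpha'<1/(2d)$, and let $x=|\log|E-E'||$. If $\lambda\ge\exp(-x^{\alpha'}/2)$, we use \eqref{main1} with the exponent $\alpha'$. Otherwise, \eqref{weak} and the H\"older continuity of $N_0$ give
\[
|N_\lambda(E)-N_\lambda(E')|\le Ce^{-q_1x}+C\exp(-q_1x^{\alpha'}/2).
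\]
In both cases the difference is at most $Ce^{-x^\alpha}$. $\Box$

\head{Proof of Corollary 1.4.} It suffices to find $c_0>0$, independent of $L$, such that
\begin{equation}\label{force}
\sum_j|\langle\psi,u_j\psi\rangle|\ge c_0
\end{equation}
for every normalized eigenfunction $\psi$ of $H_\lambda^L$ with eigenvalue $E\in I$. Indeed, \eqref{force} implies $c_0\Tr P_E\le\sum_j\|P_Eu_jP_E\|_1$. We then sum \eqref{rice}, with $g=1_J$, over the $L^d$ sites. The statement about $N_\lambda$ follows by letting $L\to\infty$.

In case (a), Floquet theory gives $H_0^L\ge\inf\sigma(H_0)$. Therefore
\[
-\lambda\sum_j\omega_j\langle\psi,u_j\psi\rangle=\langle\psi,(H_0^L-E)\psi\rangle\ge\dist(I,\sigma(H_0)),
\]
which implies \eqref{force}.

In case (b), choose $E_*$ with $\max I<E_*<\pi^2$, and let $\Pi=P_0^L((-\infty,E_*])$. The function $U=\sum_ju_j$ has its frequencies in $2\pi\Z^d$. Any two frequencies in the range of $\Pi$ are at distance less than $2\pi$. Hence $\Pi U\Pi=(\int u)\,\Pi$. The eigenvalue equation gives $\|(1-\Pi)\psi\|\le v\lambda/(E_*-\max I)$, with $v$ as in \eqref{sandwich}. So $|\langle\psi,U\psi\rangle|\ge\frac12|\int u|$ for small $\lambda$, which again implies \eqref{force}. $\Box$

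\section{Additional Comments and Conjectures.}

For every $\beta>0$, every energy $E$ and every fixed $\lambda>0$, the estimate \eqref{main2} gives
\[
\PP\{\dist(\sigma(H^L_\lambda),E)\le e^{-L^\beta}\}\le C_\lambda L^de^{-L^{\alpha\beta}} .
\]
The right side decays faster than every power of $L$. This is the form of Wegner estimate required by the multiscale analysis of \cite{vDK,St}. In that approach to localization, the sign of $u$ is thus an obstacle only to the initial length scale estimate, which we do not address here.

Theorem 1.1 and Theorem 1.2(i) assume nothing about $N_0$. For a Landau Hamiltonian they hold at the Landau levels, where $N_0$ jumps. So every single-site potential satisfying (H2) removes these jumps at every $\lambda>0$, even if it has small support and mean zero.

The local estimate \eqref{local} needs less than (H0) and (H1). The background potential may be any bounded function. By conditioning, it may also be a uniformly bounded random potential independent of $\omega$. The $\omega_j$ need not be identically distributed, and they need not have densities. If $\PP\{\omega_j\in J\}\le C|J|^\beta$ for some $\beta>0$ and all intervals $J$, then the last term in \eqref{onesite} becomes $Ck(\delta/\lambda)^\beta$. Section 3 is then unchanged, with $\lambda^{-\beta}$ in place of $\lambda^{-1}$. On the other hand, Step 1 of Proposition 2.2 uses the linearity of $H$ in $t_j$, so the method does not cover the random displacement model.

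We conjecture that, under (H0)--(H2), the IDS is locally H\"older continuous in the energy for each $\lambda>0$. The loss in our argument occurs at \eqref{norm}. If $m_j$ were bounded by a constant, we could keep $k$ fixed and take for $\delta$ a power of $\eta$, which would give H\"older continuity. We control only the tail of $m_j$. This leaves room for rare configurations in which an eigenvalue is flat to high order as a function of the coupling constants. Lemma 4.1 shows that eigenfunctions satisfying \eqref{force} always contribute a bounded density of states. Any failure of Lipschitz continuity must therefore come from eigenvalues that are nearly stationary in all the coupling constants at once.

Finally, it was conjectured in \cite{HKS}, for $u\ge0$, that the density of states remains bounded and converges as $\lambda\to0$ when $N_0$ is Lipschitz continuous. Our estimates do not decide this question.

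\begin{thebibliography}{99}

\bibitem{BH} M.\ Bebendorf, W.\ Hackbusch: Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients, {\it Numer.\ Math.} {\bf 95}, 1--28 (2003).

\bibitem{Bo} J.\ Bourgain: An approach to Wegner's estimate using subharmonicity, {\it J.\ Stat.\ Phys.} {\bf 134}, 969--978 (2009).

\bibitem{BK} J.\ Bourgain, A.\ Klein: Bounds on the density of states for Schr\"odinger operators, {\it Invent.\ Math.} {\bf 194}, 41--72 (2013).

\bibitem{BHL} K.\ Broderix, D.\ Hundertmark, H.\ Leschke: Continuity properties of Schr\"odinger semigroups with magnetic fields, {\it Rev.\ Math.\ Phys.} {\bf 12}, 181--225 (2000).

\bibitem{CM} T.\ H.\ Colding, W.\ P.\ Minicozzi II: Harmonic functions on manifolds, {\it Ann.\ of Math.} {\bf 146}, 725--747 (1997).

\bibitem{CHK1} J.\ M.\ Combes, P.\ D.\ Hislop, F.\ Klopp: H\"older continuity of the integrated density of states for some random operators at all energies, {\it Int.\ Math.\ Res.\ Not.} {\bf 2003}, 179--209.

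\bibitem{CHK2} J.\ M.\ Combes, P.\ D.\ Hislop, F.\ Klopp: An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators, {\it Duke Math.\ J.} {\bf 140}, 469--498 (2007).

\bibitem{DSS} D.\ Damanik, R.\ Sims, G.\ Stolz: Localization for one-dimensional, continuum, Bernoulli--Anderson models, {\it Duke Math.\ J.} {\bf 114}, 59--100 (2002).

\bibitem{vDK} H.\ von Dreifus, A.\ Klein: A new proof of localization in the Anderson tight binding model, {\it Commun.\ Math.\ Phys.} {\bf 124}, 285--299 (1989).

\bibitem{ESS} A.\ Elgart, M.\ Shamis, S.\ Sodin: Localisation for non-monotone Schr\"odinger operators, {\it J.\ Eur.\ Math.\ Soc.} {\bf 16}, 909--924 (2014).

\bibitem{FH1} J.\ Fischer, D.\ Hasler: On H\"older equicontinuity of the integrated density of states for random Schr\"odinger operators on $\Z^d$, arXiv:2611.25077 (2026).

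\bibitem{FH2} J.\ Fischer, D.\ Hasler: On Lipschitz equicontinuity of random Schr\"odinger operators on lattices, arXiv:2611.32521 (2026).

\bibitem{GLR} I.\ Gohberg, P.\ Lancaster, L.\ Rodman: {\it Indefinite linear algebra and applications}, Basel: Birkh\"auser, 2005.

\bibitem{HK} P.\ D.\ Hislop, F.\ Klopp: The integrated density of states for some random operators with nonsign definite potentials, {\it J.\ Funct.\ Anal.} {\bf 195}, 12--47 (2002).

\bibitem{HKS} P.\ D.\ Hislop, F.\ Klopp, J.\ H.\ Schenker: Continuity with respect to disorder of the integrated density of states, {\it Illinois J.\ Math.} {\bf 49}, 893--904 (2005).

\bibitem{HM} P.\ D.\ Hislop, C.\ A.\ Marx: Dependence of the density of states on the probability distribution, part II: Schr\"odinger operators on $\R^d$ and non-compactly supported probability measures, arXiv:1904.01118 (2019).

\bibitem{Ka} T.\ Kato: {\it Perturbation theory for linear operators}, second edition, Berlin: Springer, 1976.

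\bibitem{Kl} F.\ Klopp: Localization for some continuous random Schr\"odinger operators, {\it Commun.\ Math.\ Phys.} {\bf 167}, 553--569 (1995).

\bibitem{KV} V.\ Kostrykin, I.\ Veseli\'c: On the Lipschitz continuity of the integrated density of states for sign-indefinite potentials, {\it Math.\ Z.} {\bf 252}, 367--392 (2006).

\bibitem{LPTV} K.\ Leonhardt, N.\ Peyerimhoff, M.\ Tautenhahn, I.\ Veseli\'c: Wegner estimate and localization for alloy-type models with sign-changing exponentially decaying single-site potentials, {\it Rev.\ Math.\ Phys.} {\bf 27}, 1550007 (2015).

\bibitem{LL} J.\ Le Rousseau, G.\ Lebeau: On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations, {\it ESAIM Control Optim.\ Calc.\ Var.} {\bf 18}, 712--747 (2012).

\bibitem{RV} C.\ Rojas-Molina, I.\ Veseli\'c: Scale-free unique continuation estimates and applications to random Schr\"odinger operators, {\it Commun.\ Math.\ Phys.} {\bf 320}, 245--274 (2013).

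\bibitem{S} J.\ H.\ Schenker: H\"older equicontinuity of the integrated density of states at weak disorder, {\it Lett.\ Math.\ Phys.} {\bf 70}, 195--209 (2004).

\bibitem{St} P.\ Stollmann: {\it Caught by disorder: bound states in random media}, Boston: Birkh\"auser, 2001.

\bibitem{V} I.\ Veseli\'c: Wegner estimate and the density of states of some indefinite alloy-type Schr\"odinger operators, {\it Lett.\ Math.\ Phys.} {\bf 59}, 199--214 (2002).

\bibitem{W} F.\ Wegner: Bounds on the density of states in disordered systems, {\it Z.\ Phys.\ B} {\bf 44}, 9--15 (1981).

\end{thebibliography}
\end{document}
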